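\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\numberwithin{equation}{section}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\F}{\mathbb{F}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\title[Elation groups of finite generalised quadrangles]
{Elation groups of finite generalised quadrangles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study finite groups admitting a Kantor family, that is, the elation groups
of finite thick generalised quadrangles. We prove Kantor's conjecture that
every such group has prime power order. Equivalently, the parameters $s,t$ of a
finite thick elation generalised quadrangle are powers of the same prime.
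Frohardt proved this for $s\leq t$ in 1988. Our method is to view the lines on
the elation point as the types of a complete multipartite pregeometry, and to
examine quotients of this pregeometry after discarding a small number of
exceptional types.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

Generalised quadrangles were introduced by Tits~\cite{Tits} in 1959, the first
examples being the geometries of classical groups of rank two. In 1980
Kantor~\cite{Kantor} showed how to build a generalised quadrangle from the
cosets of a suitable family of subgroups of a finite group. The quadrangles
arising in this way are precisely the \emph{elation generalised quadrangles}.
These admit a group of automorphisms, the \emph{elation group}, which fixes
every line on some point $\infty$ and is regular on the points not collinear
with $\infty$, see \cite[Section 8.2]{PT}. Up to duality and Payne derivation
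they account for all known finite thick generalised quadrangles.

Kantor conjectured that a finite elation group is always a $p$-group. This is
the counterpart for quadrangles of the fact that a finite translation plane has
prime power order; see \cite{ThasBook,ThasCentral,ThasFro} for its history.
Frohardt~\cite{Fro} proved the conjecture for quadrangles of order $(s,t)$ with
$s\leq t$. His method, a study of Sylow subgroups, also shows that $s$ has at
most two prime divisors, and covers the cases where $s$ or $t$ is prime (see
\cite{BPS}). Chen (see \cite{ThasBook}) and Hachenberger~\cite{Hach}
independently proved the conjecture for skew translation quadrangles, in which
the elation group contains a full group of symmetries about $\infty$. To our
knowledge the general case with $s>t$ has remained open. In this paper we prove
the conjecture in full.

Our approach has parallels with the work of Giudici, Li, Pearce and
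Praeger~\cite{GLPP} on basic pregeometries. They pass to quotients in which
each non-trivial normal subgroup is intransitive on at most one type, and then
bound the number of exceptional types by counting minimal normal subgroups. The
points collinear with $\infty$, other than $\infty$ itself, fall into $t+1$ sets
of size $s$. We regard these as the types of the complete multipartite
pregeometry called $\Gamma(t+1,s)$ in \cite{GLPP}. Here irreducible modules play
the part of minimal normal subgroups: each is exceptional for at most one type.
On the remaining types we construct an imprimitive quotient whose parts have
prime power size, and we analyse it through the normal quotients given by a
chief series.

\smallskip\noindent
{\bf Some notation:}\quad Let $s,t\geq2$ be integers, let $G$ be a group of
order $s^2t$, and let $I=\{0,\ldots,t\}$. A \emph{Kantor family} of order
$(s,t)$ in $G$ consists of subgroups $A_i\leq A_i^*$ for $i\in I$, with
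$|A_i|=s$ and $|A_i^*|=st$, such that
\begin{itemize}
\item[(K1)] $A_iA_j\cap A_l=1$ whenever $i,j,l$ are distinct, and
\item[(K2)] $A_i^*\cap A_j=1$ whenever $i\neq j$.
\end{itemize}

\begin{theorem}\label{main}
A finite group admitting a Kantor family is a $p$-group for some prime $p$.
\end{theorem}

By the correspondence in \cite[Section 8.2]{PT}, this has the following
geometric form.

\begin{corollary}
If a finite elation generalised quadrangle has order $(s,t)$ with $s,t\geq2$,
then $s$ and $t$ are powers of the same prime.
\end{corollary}

The idea of the proof is as follows. Every non-trivial Sylow subgroup of $G$
has order at least $t^2$, whereas $|G|\leq t^5$. So a counterexample involves
two primes $p,q$, and its Sylow subgroups have order less than $t^3$. If $Q$ is
a Sylow $q$-subgroup, then a Sylow $p$-subgroup has order
$|G:N_G(Q)|\cdot|N_G(Q):Q|$. Proposition~\ref{split} shows that, with the primes
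suitably labelled, \emph{each} of these two factors is at least about $t^2$.
The error term leaves six pairs $(s,t)$, which we eliminate directly. The proof
uses Burnside's $p^aq^b$ theorem, but it needs neither the classification of
finite simple groups nor a computer.

\subsection{Outline of the paper}
Section~\ref{prelim} collects facts on Kantor families, their permutation
characters, and soluble groups. In Section~\ref{primes} we derive the reduction
to two primes. This goes back to Frohardt, but we need a sharper form and so we
give complete proofs. Section~\ref{generic} contains the main inequality. In
Section~\ref{parameters} we use it to show that $t\in\{10,18,48,54\}$ in any
counterexample. Section~\ref{small} treats these values and completes the proof
of Theorem~\ref{main}.

\section{Preliminaries}\label{prelim}

All groups are finite. For a prime $\ell$ and a positive rational number $x$, we
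write $x_\ell$ for the $\ell$-part of $x$. The set of right cosets of $H$ in $K$
is $[K:H]$. If $K$ acts on a module $V$, then $C_V(K)$ is the space of fixed
vectors and $K^V$ is the induced group. By the \emph{Frattini argument} we mean
the fact that if $K$ is transitive on a set and $Y$ is a Sylow subgroup of a
point stabiliser, then $N_K(Y)$ is transitive on the fixed points of $Y$.

\subsection{Kantor families}
Throughout the paper $G$ has a Kantor family of order $(s,t)$, and the elements
of $I$ are called \emph{types}. Put $\Omega_i=[G:A_i^*]$ and
$\Lambda_i=[G:A_i]$.

\begin{lemma}\label{basic}
Let $i\in I$.
\begin{itemize}
\item[(a)] If $j\neq i$, then every conjugate of $A_j$ is regular on $\Omega_i$,
and $G$ is transitive on $\Omega_i\times\Omega_j$.
\item[(b)] $G$ is the disjoint union of $A_i^*$ and the sets
$A_iA_j\setminus A_i$ with $j\neq i$.
\end{itemize}
\end{lemma}
\begin{proof}
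Part (a) follows from (K2), since $|A_i^*||A_j|=|G|$. The sets in (b) are
disjoint by (K1) and (K2), and their sizes add up to $st+t(s^2-s)=|G|$.
\end{proof}

\subsection{Permutation characters}
Let $\pi_i$ and $\lambda_i$ be the permutation characters of $G$ on $\Omega_i$
and $\Lambda_i$, and put $\psi_i=\lambda_i-\pi_i$. Define
\[
a_i=\frac1s\sum_{g\in A_i}g,\qquad b_i=\frac1{st}\sum_{g\in A_i^*}g,\qquad
S=\sum_{i\in I}a_i,\qquad \mu=1+\frac ts.
\]
On a complex $G$-module with an invariant inner product, $a_i$ and $b_i$ are the
orthogonal projections onto the fixed spaces of $A_i$ and $A_i^*$.

\begin{lemma}\label{modules}
On a non-trivial irreducible $\mathbb{C}G$-module $U$, one of the following
holds.
\begin{itemize}
\item[(i)] For some $i$ we have $a_i=b_i\neq0$, and $a_j=b_j=0$ for all $j\neq i$.
\item[(ii)] $b_i=0$ for all $i$, and $S^2=\mu S$.
\end{itemize}
\end{lemma}
\begin{proof}
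The sum of the elements of $G$ is zero on $U$. So Lemma~\ref{basic}(b) gives
$st\,b_i+s^2a_i(S-a_i)-st\,a_i=0$ on $U$, that is,
\[
a_iS=\mu a_i-(t/s)b_i .
\]
If every $b_i$ is zero, then summing over $i$ gives (ii). Suppose that
$b_i\neq0$. For $j\neq i$ we have $\langle\pi_i,\lambda_j\rangle=1$ by
Lemma~\ref{basic}(a), so $a_j=0$ and hence $b_j=0$. Thus $S=a_i$, and the
displayed equation gives $a_i=b_i$.
\end{proof}

Let $\omega=\sum_U\rank(S|_U)\chi_U$, where $U$ runs over the irreducible modules
in case (ii) and $\chi_U$ is the character of $U$. Taking the trace of $S$ on
each such module, we obtain
\begin{equation}\label{omega}
\sum_{i\in I}\psi_i=\mu\omega .
\end{equation}
This is a version of Benson's congruence~\cite{Benson}. Characters of this kind
were attached to Kantor families by Feng~\cite[Theorem 2.2]{Feng}, following work
of Ott on skew translation quadrangles. The inequality in part (c) below is
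Higman's, see \cite[1.2.3]{PT}.

\begin{corollary}\label{chars}
The following hold.
\begin{itemize}
\item[(a)] If $U$ is a $\mathbb{C}G$-module with $C_U(G)=0$, then
$C_U(A_j)\neq0$ for at most $\mu\dim U$ types $j$.
\item[(b)] $A_i$ and $A_i^*$ have the same orbits on $\Omega_i$.
\item[(c)] $s\leq t^2$. If $s=t^2$, then the $\psi_i$ are all equal and
$\langle\psi_i,\psi_i\rangle=t-1$.
\end{itemize}
\end{corollary}
\begin{proof}
In (a), the trace of $S$ on $U$ is $\sum_j\dim C_U(A_j)$, and by
Lemma~\ref{modules} its eigenvalues are at most $\mu$. The same lemma gives
$\langle\psi_i,\pi_i\rangle=0$. So $A_i$ and $A_i^*$ have equally many orbits on
$\Omega_i$, proving (b).

Let $U$ be as in Lemma~\ref{modules}(ii), and let $k_j=\rank(a_j|_U)$, the
multiplicity of $\chi_U$ in $\psi_j$. The image of $S$ contains that of $a_i$,
and on it $S-a_i=\mu-a_i$ is invertible. Hence $\rank(S|_U)\leq\sum_{j\neq i}k_j$.
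As $\sum_jk_j=\mu\rank(S|_U)$, we get $k_i\leq(t/s)\sum_{j\neq i}k_j$. For
$j\neq i$ the group $A_j$ is semi-regular on $\Lambda_i$, so
$\langle\psi_i,\psi_j\rangle=\langle\lambda_i,\lambda_j\rangle-1=t-1$. Therefore
$\langle\psi_i,\psi_i\rangle\leq t^2(t-1)/s$, and
\[
0\leq\langle\psi_i-\psi_j,\psi_i-\psi_j\rangle\leq2(t-1)(t^2/s-1).
\]
Part (c) follows.
\end{proof}

\subsection{A counting lemma}

\begin{lemma}[Counting Lemma]\label{count}
Let $h,m\geq2$ be integers, and let $X_1,\ldots,X_h$ be subsets of a finite set
$X$ with a common point $x_0$. Suppose that $|X_i|=|X|/m$ for all $i$, that
$|X_i\cap X_j|=|X|/m^2$ for $i\neq j$, and that each $X_j$ has at least $m-1$
points lying in no other $X_i$. Then $|X|\geq(h-1)^2$.
\end{lemma}
\begin{proof}
Choose $m-1$ such points in each $X_j$. Let $\varphi:X\to\mathbb{R}$ take the
value $1$ on the chosen points, $1-m$ at $x_0$, and $0$ elsewhere. Then $\varphi$
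sums to $0$ on each $X_i$ and to $\sigma=(m-1)(h-1)$ on $X$. For the standard
inner product, $\|\varphi\|^2=(m-1)(h+m-1)$.

The functions $f_i=m1_{X_i}-1_X$ are orthogonal to each other and to $1_X$. Also
$\|f_i\|^2=(m-1)|X|$ and $\varphi\cdot f_i=-\sigma$. By Bessel's inequality,
\[
\frac{\sigma^2}{|X|}\Bigl(1+\frac h{m-1}\Bigr)\leq(m-1)(h+m-1),
\]
which simplifies to $(h-1)^2\leq|X|$.
\end{proof}

\subsection{Soluble groups}
In this subsection $p$ and $q$ are distinct primes. The first lemma is standard.

\begin{lemma}\label{factor}
Let $K$ be a group and $W$ an $\F_pK$-module.
\begin{itemize}
\item[(a)] Suppose that $W$ is irreducible and $K=BC$, where the subgroup $B$
fixes a non-zero vector and the subgroup $C$ fixes a non-zero linear form. Then
$W$ is trivial.
\item[(b)] If $K$ is a $\{p,q\}$-group with Sylow $q$-subgroup $Q$, then
$\dim C_W(Q)$ is the number of trivial composition factors of $W$.
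\end{itemize}
\end{lemma}
\begin{proof}
In (a) the form is constant on the $K$-orbit of the vector. This orbit spans
$W$, so the form is $K$-invariant and $W$ is trivial. In (b) we may assume by
Maschke's theorem that $W$ is irreducible. Now apply (a) with $B=Q$ and $C$ a
Sylow $p$-subgroup.
\end{proof}

\begin{lemma}\label{permute}
Let $K$ be a soluble $\{p,q\}$-group with Sylow $q$-subgroup $Q$, and let
$B\leq K$ be such that $Y=B\cap Q$ is a Sylow $q$-subgroup of $B$. Suppose that,
whenever $L_1/L_2$ is an elementary abelian $p$-section of $K$ with $L_1,L_2$
normalised by $Q$, every $Y$-invariant subgroup of $L_1/L_2$ is $Q$-invariant.
Then $BQ$ is a subgroup.
\end{lemma}
\begin{proof}
Let $K$ be a counterexample of least order. The hypotheses pass to
$\langle B,Q\rangle$ and to quotients. Hence $K=\langle B,Q\rangle$, and $K=BVQ$
for every minimal normal subgroup $V$. In particular, neither $B$ nor $Q$
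contains a non-trivial normal subgroup of $K$, so $O_q(K)=1$. Fix such a $V$; it
is a $p$-group. The subgroup $B\cap V$ is normalised by $B$, and hence by $Q$, so
$B\cap V=1$. Note that $BV$ contains a Sylow $p$-subgroup of $K$, and that
$B\neq1$.

Let $L/V$ be any minimal normal subgroup of $K/V$. Suppose that $L$ is a
$p$-group. Then $L\leq BV$ and $V\leq Z(L)$, so $L=V\times(B\cap L)$ is
elementary abelian. Now $B\cap L\neq1$ is normalised by $B$, and hence by $Q$,
which is a contradiction. Thus $O_p(K/V)=1$ and $L/V$ is a $q$-group.

It follows that $V$ is the Fitting subgroup of $K$, so $C_K(V)=V$. By the
Frattini argument $K_0=N_K(Q\cap L)$ satisfies $K=VK_0$. Moreover
$V\cap K_0=C_V(L)=1$ and $Q\leq K_0$.

Every $B$-invariant subgroup of $V$ is normal in $K$, so $B$ acts irreducibly on
$V$. It acts faithfully since $B\cap V=1$. Hence $O_p(B)=1$, the group $R=O_q(B)$
is non-trivial, and $C_V(R)=1$. Also $R\leq Y\leq K_0$. Let $vx\in B$, with
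$v\in V$ and $x\in K_0$. Then $R^v=R^{x^{-1}}\leq K_0$, so
$[R,v]\leq V\cap K_0=1$ and $v=1$. Thus $\langle B,Q\rangle\leq K_0<K$, a
contradiction.
\end{proof}

\section{Prime divisors of the parameters}\label{primes}

We write $k=s/t$, which need not be an integer. Thus $|G|=t^3k^2$.

\begin{proposition}\label{twoprimes}
Suppose that $|G|$ is not a prime power. Then the following hold.
\begin{itemize}
\item[(a)] $|G|$ has exactly two prime divisors, and each divides both $s$ and $t$.
\item[(b)] $t^2<|G|_\ell<t^3$ for each of these primes $\ell$.
\item[(c)] $1<k<t$, and the numerator of $k+1$ divides $s(t^2-1)$.
\end{itemize}
\end{proposition}

The proof rests on the next three lemmas.

\begin{lemma}\label{sylow}
Let $\ell$ be a prime dividing $s$, and let $K\unlhd G$ be contained in every
$A_i^*$. Then $|G/K|_\ell\geq t^2$. In particular $|G|_\ell\geq t^2$.
\end{lemma}
\begin{proof}
Let $P$ be a Sylow $\ell$-subgroup of $G$. For each $i$, some conjugate of the
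pair $(A_i,A_i^*)$ meets $P$ in a pair $(P_i,P_i^*)$ of Sylow $\ell$-subgroups.
For $i\neq j$, Lemma~\ref{basic}(a) gives $P_i^*\cap P_j=1$, and so $P=P_i^*P_j$
by order. Apply Lemma~\ref{count} with $X=P/(P\cap K)$, $X_i=P_i^*/(P\cap K)$ and
$m=s_\ell$. The non-identity elements of $P_j$ give $m-1$ points which lie only
in $X_j$.
\end{proof}

\begin{lemma}\label{sameprimes}
The integers $s$ and $t$ have the same prime divisors.
\end{lemma}
\begin{proof}
Let $\ell$ be a prime. An idempotent $\varepsilon\in\mathbb{Q}G$ with
$\ell$-integral coefficients generates a projective $\ell$-adic module. Its
character $\sum_U\rank(\varepsilon|_U)\chi_U$ therefore vanishes on the
$\ell$-singular elements, that is, those of order divisible by $\ell$ (see
\cite[Section 16.2]{Serre}). By Lemma~\ref{modules}, $S$ is diagonalisable, with
eigenvalues among $0$, $1$, $\mu$ and $t+1$.

Suppose first that $\ell$ divides $s$ but not $t$. The element $sS$ has integer
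coefficients, and among $0$, $s$, $s+t$, $s(t+1)$ only $s+t$ is prime to $\ell$.
So the projection onto the $\mu$-eigenspace of $S$ is an $\ell$-integral
polynomial in $sS$. Hence $\omega$ vanishes on $\ell$-singular elements.

Let $R$ be a Sylow $\ell$-subgroup of $A_0$ and let $1\neq g\in R$. For $j\neq0$
we have $\psi_j(g)=0$ by Lemma~\ref{basic}(a), so \eqref{omega} gives
$\lambda_0(g)=\pi_0(g)$. The fibres of the map $\Lambda_0\to\Omega_0$ have size
$t$, which is prime to $\ell$. So $g$ has at least one, and therefore exactly
one, fixed element in each fibre that it preserves. Thus $R$ is semi-regular on
the $t-1$ cosets of $A_0$ in $A_0^*$ other than $A_0$. Hence
$|G|_\ell=|R|^2<t^2$, contrary to Lemma~\ref{sylow}.

Suppose now that $\ell$ divides $t$ but not $s$. Then $S$ is $\ell$-integral and
$1$, $\mu$, $t+1$ are $\ell$-adic units, so the projection onto the image of $S$
is $\ell$-integral. The corresponding character is $1+\sum_i(\pi_i-1)+\omega$.
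It vanishes on $\ell$-singular elements, as does each $\lambda_i$. Together with
\eqref{omega}, this gives
\begin{equation}\label{constant}
\sum_{i\in I}\pi_i(g)=s+t\qquad\text{for every $\ell$-singular $g\in G$.}
\end{equation}

Let $R$ be a Sylow $\ell$-subgroup of $G$, let $N=N_G(R)$, and let $\Delta_i$ be
the set of fixed points of $R$ in $\Omega_i$. There exists $x\in\Delta_i$. By
Corollary~\ref{chars}(b), every orbit of $G_x$ on $\Omega_i$ has length dividing
$s$, and so meets $\Delta_i$. Hence $|\Delta_i|\geq2$. For $i\neq j$, the group
$N$ is transitive on $\Delta_i\times\Delta_j$ by the Frattini argument. So a
non-trivial irreducible character of $N$ occurs in the permutation character on
$\Delta_i$ for at most one $i$.

Take $1\neq g\in R$. The class $g^N$ has fewer than $t$ elements. So for some
$i$, the permutation characters of $N$ on $g^N$ and on $\Delta_i$ share only the
trivial constituent. Then $C_N(g)$ is transitive on $\Delta_i$. The
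$\ell$-elements of $N$ lie in $R$, so some $y\in C_N(g)$ of order prime to $\ell$
moves a point of $\Delta_i$. Now $gy$ is $\ell$-singular and has fewer fixed
points than $g$ in $\bigcup_j\Omega_j$. This contradicts \eqref{constant}.
\end{proof}

The next proof shows that a quadrangle with $s=t^2$ arising from $G$ is a skew
translation quadrangle. Its last step could be replaced by the theorem of Chen
and Hachenberger.

\begin{lemma}\label{extremal}
If $s=t^2$, then $|G|$ is a prime power.
\end{lemma}
\begin{proof}
By Corollary~\ref{chars}(c), the $\psi_i$ are all equal to a character $\psi$.
Let $g\neq1$. If $g$ is conjugate into some $A_j$, then $\psi(g)=0$ by
Lemma~\ref{basic}(a). Otherwise $\psi(g)=-\pi_i(g)$ for all $i$. In either case
$-s\leq\psi(g)\leq0$. From $\psi(1)=s(t-1)$, $\langle\psi,1\rangle=0$ and
$\langle\psi,\psi\rangle=t-1$ we obtain
\[
\sum_{g\neq1}\psi(g)=-s(t-1),\qquad\sum_{g\neq1}\psi(g)^2=s^2(t-1).
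\]
Hence $\psi(g)=-s$ for exactly $t-1$ elements $g$, and these act trivially on
every $\Omega_i$. So the kernel $K$ of $G$ on $\bigcup_i\Omega_i$ is
$A_0^*\cap A_1^*$, of order $t$. By Lemma~\ref{sylow}, $s_\ell\geq t$ for each
prime $\ell$ dividing $s$. Since $s=t^2$, there is only one such prime.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{twoprimes}]
Corollary~\ref{chars}(c) and Lemma~\ref{extremal} give $k<t$, so $|G|<t^5$. By
Lemma~\ref{sameprimes}, each prime divisor $\ell$ of $|G|$ divides both $s$ and
$t$. In particular $t$ is not a prime power, so $|G|_\ell>t^2$ by
Lemma~\ref{sylow}. Parts (a) and (b) follow, and $|G|>t^4$ gives $k>1$. Finally,
$\omega(1)=s(t^2-1)k/(k+1)$ by \eqref{omega}, and this is an integer.
\end{proof}

\section{Generic types and their quotients}\label{generic}

\subsection{Definitions}
By Proposition~\ref{twoprimes} and Burnside's theorem, a counterexample to
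Theorem~\ref{main} is soluble. We assume the following for the rest of the paper.

\begin{hypothesis}\label{hyp}
The order of $G$ has exactly two prime divisors $p$ and $q$, and $G$ has a normal
subgroup of index $p$. If $G$ has a subgroup of index $2$, then $p=2$. We fix a
Sylow $q$-subgroup $Q$, and put $N=N_G(Q)$, $e=|G:N|$ and $c=|N:Q|$.
\end{hypothesis}

Thus $ec=|G|_p=s_p^2t_p$ and $\mu<2$. Also $c\geq p$ by the Frattini argument.

Fix a chief series $G=G_0>G_1>\cdots>G_z=1$. We call those factors $G_{a-1}/G_a$
which are $p$-groups the \emph{$p$-factors}. Let $M$ be their direct sum, an
$\F_pG$-module. Let $U_1,\ldots,U_r$ be the non-trivial irreducible constituents
of $M$ as an $\F_pQ$-module, each isomorphism class being listed once.

For each type $i$ choose a conjugate $(B_i,B_i^*)$ of the pair $(A_i,A_i^*)$ such
that $Q_i=Q\cap B_i$ and $Q_i^*=Q\cap B_i^*$ are Sylow $q$-subgroups of $B_i$ and
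$B_i^*$. By Lemma~\ref{basic}(a),
\begin{equation}\label{products}
G=B_i^*B_j\quad\text{and}\quad Q=Q_i^*Q_j\qquad\text{for }i\neq j.
\end{equation}
Put $c_j=|N_{B_j}(Q_j):Q_j|$. Apply Corollary~\ref{chars}(a) to a linear
character of order $p$. As $\mu<2$, at most one $B_j$ lies in its kernel. Hence,
by the Frattini argument,
\begin{equation}\label{cj}
c_j>1\quad\text{for all types $j$, with at most one exception.}
\end{equation}

We call a type $i$ \emph{generic} if $\End_{Q_i^*}(M)=\End_Q(M)$, and we let
$\nu$ be the number of types that are not generic. The aim of this section is the
following inequality.

\begin{proposition}\label{split}
$\nu+r\geq t-\sqrt{\min(e,c)}$.
\end{proposition}

\subsection{Fixed points in quotients}
For $H\leq G$ and $V=G_{a-1}/G_a$, put $V_H=(H\cap G_{a-1})G_a/G_a$. If
$Q\leq H$, define the $\F_pQ$-module
\[
T(H)=\bigoplus_V V/V_H,
\]
where $V$ runs over the $p$-factors. It has order $|G:H|$.

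\begin{lemma}\label{fixed}
Suppose that $Q\leq H\leq G$, that $G=HB$ for a subgroup $B$, and that $Y\leq Q$
is a Sylow $q$-subgroup of $B$. Then $Y$ has exactly $|C_{T(H)}(Y)|$ fixed points
in $[G:H]$, and $N_B(Y)$ is transitive on them.
\end{lemma}
\begin{proof}
Consider the normal quotients $[G:HG_a]$ of $[G:H]$. In each of them $N_B(Y)$ is
transitive on the fixed points of $Y$, by the Frattini argument. So, under the
map $[G:HG_a]\to[G:HG_{a-1}]$, all fibres over fixed points of $Y$ contain equally
many fixed points of $Y$. The fibre over the trivial coset is isomorphic as an
$H$-set to $V/V_H$, where $V=G_{a-1}/G_a$. It is a single point if $V$ is a
$q$-group. The result follows on multiplying over all $a$.
\end{proof}

Taking $H=Y=Q$ and $B=G$ gives $|C_M(Q)|=c$. So by Lemma~\ref{factor}(b), $c$ is
the product of the orders of the central $p$-factors, and $e$ is the product of
the orders of the non-central ones.

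\begin{lemma}\label{quotient}
Let $i$ be generic. Then $H_i=B_i^*Q$ is a subgroup of index $s_p$ in $G$, and
$T_i=T(H_i)$ has the following properties.
\begin{itemize}
\item[(a)] If $j\neq i$, then $B_j\cap H_i=Q_j$ and $|C_{T_i}(Q_j)|=c_j$.
\item[(b)] $C_{T_i}(Q_i)=C_{T_i}(Q)$.
\end{itemize}
\end{lemma}
\begin{proof}
By Maschke's theorem and the double centraliser theorem, $Q_i^*$ and $Q$ span the
same algebra of endomorphisms of $M$. They therefore do so on every
$\F_pQ$-module $W$ whose irreducible constituents occur in $M$. So they have the
same invariant subspaces in $W$. Since $c>1$ we may also apply this to
$W\oplus\F_p$, which shows that $C_W(Q_i^*)=C_W(Q)$.

By the Jordan--H\"older theorem for groups with operators, every section as in
Lemma~\ref{permute} is such a module $W$. Hence $H_i$ is a subgroup. Its order is
$st\,|Q:Q_i^*|=sts_q$, so its index is $s_p$.

Let $j\neq i$. Then $G=H_iB_j$, so $B_j\cap H_i$ has order $s_q$ and equals
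$Q_j$. Part (a) now follows from Lemma~\ref{fixed} with $B=B_j$ and $Y=Q_j$.

For (b), let $V=G_{a-1}/G_a$ be a $p$-factor and put $W=V/V_{H_i}$. As a
$B_i^*$-set, $W$ is isomorphic to a subset of $[G:H_iG_a]$, and the latter is a
quotient of the $G$-set $\Omega_i$. By Corollary~\ref{chars}(b), the groups $B_i$
and $B_i^*$ have the same orbits on $W$. So a composition series of $W$ for
$B_i^*$ is also one for $B_i$, and the same factors are trivial. By
Lemma~\ref{factor}(b), $C_W(Q_i)=C_W(Q_i^*)$, and we saw above that this is
$C_W(Q)$.
\end{proof}

The sets $\Sigma_i=[G:H_i]$ form an imprimitive quotient of the truncation of our
pregeometry to the generic types. We write $x_i$ for the trivial coset in
$\Sigma_i$. The next lemma shows that, after discarding at most $r$ further
types, each $Q_j$ has no more fixed points there than $Q$ has.

\begin{lemma}\label{exact}
Suppose that $t-\nu-r\geq1$. Then there are a set $J$ of at least $t+1-\nu-r$
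generic types and an integer $m\geq2$ with the following property. For distinct
$i,j\in J$ we have $c_j=m$, and $Q_j$ and $Q$ have the same set $\Delta_i$ of
fixed points in $\Sigma_i$, where $|\Delta_i|=m$.
\end{lemma}
\begin{proof}
For generic $i$, let $v_i\in\mathbb{Q}^r$ list the multiplicities of
$U_1,\ldots,U_r$ in $T_i$. All the $T_i$ have order $s_p$. So for each generic
$j$ there is an affine function $f_j$ on $\mathbb{Q}^r$ such that
\[
f_j(v_i)=\dim C_{T_i}(Q_j)-\log_pc_j\qquad\text{for all generic }i.
\]
By Lemma~\ref{quotient}(a), $f_j(v_i)=0$ whenever $i\neq j$. Let $J$ be the set
of generic $j$ with $f_j(v_j)=0$, and let $E$ be the set of the other generic
types.

Applying the functions $f_j$ shows that the $v_j$ with $j\in E$ are affinely
independent, and that they remain so when any one $v_i$ with $i\in J$ is added.
There are at least $r+2$ generic types. Hence $J\neq\varnothing$, and then
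$|E|\leq r$. Thus $|J|\geq t+1-\nu-r\geq2$.

For distinct $i,j\in J$, Lemma~\ref{quotient} gives
\[
|C_{T_j}(Q)|=|C_{T_j}(Q_j)|=c_j=|C_{T_i}(Q_j)|\geq|C_{T_i}(Q)|.
\]
By symmetry equality holds throughout. The common value $m$ is at least $2$ by
\eqref{cj}. By Lemma~\ref{fixed}, both $Q_j$ and $Q$ fix exactly $m$ points of
$\Sigma_i$, and $Q_j\leq Q$.
\end{proof}

\subsection{Proof of Proposition~\ref{split}}
We need one further consequence of (K1).

\begin{lemma}\label{manysylows}
$e>t_p$.
\end{lemma}
\begin{proof}
Let $I_0$ be the set of types $j$ for which $A_j$ is transitive, by conjugation,
on the $e$ Sylow $q$-subgroups of $G$. By Corollary~\ref{chars}(a), applied to the
deleted permutation module, $|I\setminus I_0|\leq\mu(e-1)$.

If $j\in I_0$, then $Q\cap A_j$ and $Q\cap A_j^*$ are Sylow subgroups of $A_j$
and $A_j^*$. Suppose that $i\in I_0$, and intersect the partition in
Lemma~\ref{basic}(b) with $Q$. This gives
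\[
s_qt_q+(|I_0|-1)s_q(s_q-1)\leq s_q^2t_q,
\]
so $|I_0|\leq t_q+1$. Hence $\mu(e-1)\geq t-t_q=t_q(t_p-1)>\mu(t_p-1)$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{split}]
We may assume that $t-\nu-r\geq1$. Let $J$, $m$ and $\Delta_i$ be as in
Lemma~\ref{exact}. It suffices to show that both $c$ and $e$ are at least
$(|J|-1)^2$. For distinct $i,j\in J$ the group $G$ is transitive on
$\Sigma_i\times\Sigma_j$, and so $N$ is transitive on $\Delta_i\times\Delta_j$.

First take $X=N/Q$ and $X_i=(N\cap H_i)/Q$ for $i\in J$. These subgroups have
index $m$, and their pairwise intersections have index $m^2$. In particular
$c\geq m^2$. Put $H=\bigcap_{i\in J}H_i$. Let $j\in J$ and
$y\in N_{B_j}(Q_j)$. Then $x_j^y=x_j$. For $i\in J\setminus\{j\}$ the point
$x_i^y$ is fixed by $Q_j$, and hence by $Q$. Thus $Q^{y^{-1}}\leq H$, and by
Sylow's theorem there is $h\in H$ with $hy\in N$. The element $hy$ maps $x_i$ to
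$x_i^y$ for every $i\in J$. Since $B_j\cap H_i=Q_j$ for $i\neq j$, the $m-1$
non-trivial cosets $Q_jy$ give $m-1$ distinct elements of $X_j$ lying in no other
$X_i$. By Lemma~\ref{count}, $c\geq(|J|-1)^2$.

Next put $m'=s_p/m$. If $m'=1$, then $c\geq s_p^2$ and so $e\leq t_p$, contrary
to Lemma~\ref{manysylows}. Hence $m'\geq2$. Now let $X$ be the set of Sylow
$q$-subgroups of $G$, and let $X_i$ consist of those contained in $H_i$. Each
$X_i$ contains $Q$. Every member of $X$ fixes $m$ of the $s_p$ points of
$\Sigma_i$, and $m^2$ of the $s_p^2$ points of $\Sigma_i\times\Sigma_j$. Double
counting gives $|X_i|=e/m'$ and $|X_i\cap X_j|=e/(m')^2$.

For $j\in J$, the group $B_j$ has $s_p/c_j=m'$ Sylow $q$-subgroups $Q_j^y$, with
$y\in B_j$. We have $Q^y\in X_j$ and $Q^y\cap B_j=Q_j^y$. If $Q_j^y\neq Q_j$,
then $Q^y$ lies in no other $X_i$, because $B_j\cap H_i=Q_j$. So
Lemma~\ref{count} applies again, and $e\geq(|J|-1)^2$.
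\end{proof}

\section{The possible parameters}\label{parameters}

\begin{proposition}\label{six}
Under Hypothesis~{\em\ref{hyp}}, the pair $(t,k)$ is one of $(10,4)$, $(10,8)$,
$(18,8)$, $(18,16)$, $(48,27)$ and $(54,32)$.
\end{proposition}

To prove this we estimate $\nu$. Let $n_a=\dim U_a$, numbered so that
$n_1\geq\cdots\geq n_r$, and let $n=\sum_an_a$. We have $r\geq1$ by
Lemma~\ref{manysylows}, and $p^n\leq e$. Let $o$ be the multiplicative order of
$p$ modulo $q$. Recall that a non-trivial irreducible $\F_pQ$-module has
dimension $o$ times a power of $q$, and that its endomorphism field contains
$\F_{p^o}$.

Say that an $\F_pQ$-module $W$ \emph{detects} the type $i$ if
$C_W(Q_i^*)\neq C_W(Q)$. Let $\nu_a$ be the number of types detected by
$U_a\oplus\End(U_a)$. For $a<b$, let $\nu_{ab}$ be the number detected by
$\Hom(U_b,U_a)$.

\begin{lemma}\label{nu}
The following hold.
\begin{itemize}
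\item[(a)] $\nu\leq\sum_a\nu_a+\sum_{a<b}\nu_{ab}$.
\item[(b)] $\nu_a\leq n_a^2/o$. Also $\nu_{ab}\leq n_an_b/d$, where $d$ is the
least number of the form $oq^x$, with $x\geq0$ an integer, such that
$d\geq n_a/n_b$.
\item[(c)] $\nu+r\leq n^2/o+1$.
\item[(d)] $\nu_a$ is at most the number of maximal subgroups of $Q^{U_a}$. The
number $\nu$ is at most the number of maximal subgroups of $Q^M$, and at most the
number of conjugacy classes of maximal subgroups of $G^M$.
\end{itemize}
\end{lemma}
\begin{proof}
The non-generic types are those detected by $\End(M)$, and dual modules detect
the same types. This gives (a).

By \eqref{products}, Maschke's theorem and Lemma~\ref{factor}(a), an irreducible
module detects at most one type. The module $U_a\oplus\End(U_a)$ has at most
$1+(n_a^2-o)/o$ non-trivial constituents. If $W$ is a constituent of
$\Hom(U_b,U_a)$, then $W$ is non-trivial and $U_a$ is an image of $W\otimes U_b$,
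so $\dim W\geq d$. This proves (b). Hence
$\nu\leq n^2/o-\sum_{a<b}n_an_b/o\leq n^2/o-(r-1)$, which is (c).

If $W$ detects $i$, then the image of $Q_i^*$ lies in a maximal subgroup of
$Q^W$. By \eqref{products}, different types need different maximal subgroups.
Likewise, if $i$ is not generic, then the image of $B_i^*$ lies in a maximal
subgroup of $G^M$. By Lemma~\ref{basic}(a), different types need non-conjugate
maximal subgroups. Part (d) follows.
\end{proof}

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{|rl|rl|rl|}
\hline
$t$&$k$&$t$&$k$&$t$&$k$\\
\hline\hline
6&none&144&$36,72,108$&80&$50$\\
12&$6$&162&$\frac{64}3,\frac{128}3,64,\frac{256}3,128$&14&$8$\\
18&$\mathbf{8},\mathbf{16}$&192&$\frac{81}2,81,\frac{243}2,162$&28&none\\
24&$18$&216&$48,96,144,192$&56&$28$\\
36&$24$&288&$54,108,162,216$&98&$64$\\
48&$\mathbf{27}$&324&$\mathbf{64},128,192,256$&112&$14,28,56,98$\\
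54&$\mathbf{32}$&10&$\mathbf{4},\mathbf{8}$&196&$32,\mathbf{64},128$\\
72&$12,24,36,48$&20&none&15&none\\
96&$27,54,81$&40&$10,20$&39&$\mathbf{9},27$\\
108&$16,32,48,64,96$&50&$32$&62&$32$\\
\hline
\end{tabular}
\smallskip
\caption{The candidates in the proof of Proposition~\ref{six}.}\label{table}
\end{table}

\begin{proof}[Proof of Proposition~\ref{six}]
Put $\tau(t)=t-1-t^{3/4}$. Since $ec=|G|_p<t^3$, Proposition~\ref{split} and
Lemma~\ref{nu}(c) give
\begin{equation}\label{numeric}
n^2/o>\tau(t),\qquad o\mid n,\qquad p^{n+1}\leq|G|_p<t^3.
\end{equation}
We first show that $t$ appears in Table~\ref{table}. The table contains $15$,
$39$, $62$, and all the numbers $2^a3^b\leq324$, $2^a5^b\leq80$ and
$2^a7^b\leq196$ with $a,b\geq1$.

By \eqref{numeric}, $\tau(t)/(3\log_pt-1)^2<1/o$. The left side increases with
$p$. For $p\leq5$ it also increases with $t$ when $t\geq100$, since the
logarithmic derivative of the numerator exceeds $1/t$ and that of the denominator
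does not. Evaluating it at the stated bounds gives the following.
\[
\begin{array}{c|ccccccc}
(p,q)&(2,3)&(2,7)&(2,5)&(2,\geq11)&(3,2)&(3,\geq5)&p\geq5\\ \hline
o&2&3&4&\geq5&1&\geq3&\geq1\\
t<&432&240&160&124&288&100&100
\end{array}
\]
We now go through these ranges using \eqref{numeric}.

Let $p=2$. If $q\leq7$, the only values not in the table are $t=384$, $224$ and
$100$. For these $n\leq24$, $21$ and $16$ respectively, and $n^2/o<\tau(t)$. If
$q\geq11$, then $n\leq19$. When $o\geq10$ this gives
$n^2/o=o\leq t/2-1<\tau(t)$. When $o\leq9$ we have $t\in\{34,62,68\}$, and $t=34$
and $t=68$ fail since $n^2/o\leq8$ and $32$ respectively.

Let $p=3$ and $q\geq5$. Then $n\leq11$. If $o=3$, then $t=39$. Otherwise
$n^2/o\leq20$, so $t\in\{15,21,33\}$. For these $n^2/o\leq6<\tau(t)$.

Let $p=5$ and $q$ be odd. Then $o\geq2$ and $n\leq7$, so $n^2/o\leq18$ and
$t=15$.

Let $p\geq7$. We obtain successively $n\leq6$, $t<59$, $n\leq5$, $t<43$, $n\leq4$
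and $t<30$. The values not in the table are $21$, $22$ and $26$, and for these
$n^2\leq9<\tau(t)$.

Thus $t$ is in the table. By Proposition~\ref{twoprimes}, the rational number $k$
involves only the primes $p$ and $q$, and
\[
t_pk_p^2>t_q^2,\qquad t_qk_q^2>t_p^2,\qquad k<t.
\]
Table~\ref{table} lists all solutions $k$ of these inequalities. Those for which
the numerator of $k+1$ divides $s(t^2-1)$ are in bold. Apart from the six pairs
in the statement, they are $(39,9)$, $(196,64)$ and $(324,64)$. For these $|G|$
is $3^713^3$, $2^{18}7^6$ and $2^{18}3^{12}$ respectively. For either choice of
$p$, the bound $p^{n+1}\leq|G|_p$ gives $n^2/o\leq12$, $97$ and $145$
respectively. In each case this is less than $\tau(t)$.
\end{proof}

\section{The cases of Proposition~\ref{six}}\label{small}

In the remaining cases Proposition~\ref{split} forces $c$ to be small, and we
need a second lower bound for $c$. For a non-central $p$-factor $V$, let
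$\beta(V)$ be the number of types $j$ with $C_V(Q_j)\neq0$. Let $\beta$ be the
sum of the $\beta(V)$ over all non-central $p$-factors.

\begin{lemma}\label{beta}
Let $V$ be a non-central $p$-factor.
\begin{itemize}
\item[(a)] $\beta\geq t-(c-1)/(p-1)$.
\item[(b)] $\beta(V)\leq\mu\,|G^V|_p\dim V$.
\item[(c)] If $Q^V$ is abelian, then $\beta(V)\leq\mu\dim V$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) At least $t+1-\beta$ types $j$ have $C_W(Q_j)=0$ for every non-central
$p$-factor $W$. For such a $j$, we claim that $Q$ is the only Sylow $q$-subgroup
$Q'$ containing $Q_j$. Suppose that $Q'G_{a-1}=QG_{a-1}$, and work modulo $G_a$,
with $W=G_{a-1}/G_a$. Then $Q'=Q^w$ for some $w\in W$. If $W$ is a $q$-group or is
central, then $Q'=Q$. Otherwise $Q_j\leq Q\cap Q^w=C_Q(w)$, so $w=1$. The claim
follows by induction on $a$.

Hence $N_{B_j}(Q_j)\leq N$. By \eqref{cj}, for at least $t-\beta$ types $j$ the
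group $B_j\cap N$ has a subgroup of order $p$. These subgroups are pairwise
non-conjugate by Lemma~\ref{basic}(a). So by Sylow's theorem their images in
$N/Q$ are distinct, and $(t-\beta)(p-1)\leq c-1$.

(b) Since $p\neq q$, we can lift the $\F_pQ^V$-module $V$ to a complex
$Q^V$-module $\tilde V$, preserving the dimension of the fixed space of each
subgroup. By Lemma~\ref{factor}(b), $C_{\tilde V}(Q)=0$. So the induced
$G^V$-module $U$ has $C_U(G)=0$, and its dimension is $|G^V|_p\dim V$. We have
$B_j^V\cap Q^V=Q_j^V$. By Mackey's formula, $C_V(Q_j)\neq0$ therefore implies
$C_U(B_j)\neq0$. Now apply Corollary~\ref{chars}(a).

(c) As $O_p(G^V)=1$, the Fitting subgroup of $G^V$ is a $q$-group containing its
own centraliser, so it equals $Q^V$. Thus $Q^V$ is an abelian normal subgroup,
regular on the set $\Sigma$ of cosets of a Sylow $p$-subgroup of $G^V$. The
permutation module $\mathbb{C}\Sigma$ is a sum of one-dimensional weight spaces,
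one for each linear character of $Q^V$. Let $U$ be the sum of those whose
characters occur in $\tilde V$. Then $U$ is a $G$-submodule with $C_U(G)=0$ and
$\dim U\leq\dim V$.

If $C_V(Q_j)\neq0$, then one of these characters is trivial on $Q_j$. A Sylow
$p$-subgroup of $B_j$ fixes a point of $\Sigma$, and the $B_j$-orbit of this
point is a $Q_j$-orbit. The characteristic function of that orbit has non-zero
projection onto $U$. Hence $C_U(B_j)\neq0$, and Corollary~\ref{chars}(a) applies
again.
\end{proof}

For reference, the six pairs of Proposition~\ref{six} give the following values.
\[
\begin{array}{c|cccc}
t&10&18&48&54\\ \hline
|G|&2^75^3\text{ or }2^95^3&2^93^6\text{ or }2^{11}3^6&2^{12}3^9&2^{13}3^9
\end{array}
\]
If $t\neq10$, then $\mu\leq9/8$. We use Proposition~\ref{split} and
Lemma~\ref{nu} below without further reference.

\begin{lemma}\label{ten}
$t\neq10$.
\end{lemma}
\begin{proof}
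Suppose that $t=10$. Then $\min(e,c)\leq16$, so $\nu+r\geq6$ and $n^2/o\geq5$. If
$p=5$, then $n\leq2$, which is impossible. So $p=2$ and $o=4$, and we must have
$n=8$, $n_1=n_2=4$ and $c=2$. Since $|\GL(4,2)|_5=5$, the group $Q^M$ has order
at most $25$, and so it has at most six maximal subgroups. Thus
$\nu+r\leq8<10-\sqrt2$, a contradiction.
\end{proof}

\begin{lemma}\label{ptwo}
If $t\in\{18,48,54\}$, then $p\neq2$.
\end{lemma}
\begin{proof}
Suppose that $p=2$. Then $n\leq12$, with $n\leq10$ unless $t=54$. So each $n_a$
is $2$ or $6$; say these values occur $x$ and $y$ times respectively.

If $n_a=2$, then $|Q^{U_a}|=3$ and $\nu_a\leq1$. If $n_a=6$, then $Q^{U_a}$ is an
irreducible subgroup of the Sylow $3$-subgroup $C_3\wr C_3$ of $\GL(6,2)$. Every
subgroup of $C_3\wr C_3$ other than the reducible base group is $2$-generated, so
$\nu_a\leq4$. Also $\nu_{ab}\leq2$, unless $n_a=n_b=6$, when $\nu_{ab}\leq18$.
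Hence
\[
\nu+r\leq
\begin{cases}
x^2+x&\text{if }y=0,\\
x^2+3x+5&\text{if }y=1,\\
28&\text{if }y=2.
\end{cases}
\]
This is at most $30$ for $t=48$ and at most $42$ for $t=54$. In both cases it is
less than $t-8$, while $\min(e,c)\leq64$. This is a contradiction.

So $t=18$. Then $\min(e,c)\leq32$, and hence $\nu+r\geq13$. If $y=1$, this forces
$x=2$ and $c=2$, and then $\nu+r\leq15<18-\sqrt2$. Therefore $y=0$ and $x\geq4$.
Now $Q^M$ is abelian, and either $e=2^8$ and $c\leq8$, or $e=2^{10}$ and $c=2$.
Lemma~\ref{beta}(a) and (c) give $19-c\leq\beta\leq\frac98\log_2e$, which fails
in both cases.
\end{proof}

\begin{lemma}\label{pthree}
If $t\in\{18,48,54\}$, then $p\neq3$.
\end{lemma}
\begin{proof}
Suppose that $p=3$. Then $o=1$, the $n_a$ are powers of $2$, and
$\nu_{ab}\leq n_b^2$. Hence
\begin{equation}\label{partition}
\nu+r\leq\sum_{a=1}^r(1+an_a^2).
\end{equation}

Let $V$ be a non-central $3$-factor and put $R=O_2(G^V)$. Since $O_3(G^V)=1$, a
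Sylow $3$-subgroup of $G^V$ acts faithfully on $R/\Phi(R)$. The Sylow
$2$-subgroups of $\GL(3,3)$ and $\GL(4,3)$ are $SD_{16}\times C_2$ and
$SD_{16}\wr C_2$. As $SD_{16}$ is metacyclic, their subgroups need at most $3$
and $5$ generators respectively. Now $|\GL(3,2)|_3=3$ and $|\GL(5,2)|_3=9$, so
\begin{equation}\label{threepart}
|G^V|_3\leq3\ \text{ if }\dim V\leq3,\qquad|G^V|_3\leq9\ \text{ if }\dim V=4.
\end{equation}
In all cases $|G^V|_3\leq|G|_3/|V|$.

Suppose first that $t$ is $48$ or $54$. Then $\min(e,c)\leq81$, so
$\nu+r\geq39$ and $n\geq7$. Hence $c\leq9$ and $\nu+r\geq45$. For a partition of
$7$ or $8$ into powers of $2$, the right side of \eqref{partition} is at most
$44$, unless the partition is $(8)$ or $(4,4)$. So $e=3^8$, $c=3$, and each
non-central $3$-factor $V$ has dimension $4$ or $8$. Then $|G^V|_3\leq9$, so the
chief factors of $G^V$ that are $3$-groups are all central. Thus
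$|G^V|_3\leq c=3$. Lemma~\ref{beta} gives $t-1\leq\beta\leq24\mu\leq27$, a
contradiction.

So $t=18$. Then $\min(e,c)\leq27$, so $\nu+r\geq13$ and $n\geq4$. Hence $c\leq9$
and $\nu+r\geq15$.

Suppose that $c=3$, so that $e=3^5$. By Hypothesis~\ref{hyp}, $G$ has no subgroup
of index $2$, and so no non-central $3$-factor has dimension $1$. Thus there is
one such factor of dimension $5$, or there are two, of dimensions $2$ and $3$.
For each of them $|G^V|_3\leq3$. Lemma~\ref{beta} gives
$17\leq\beta\leq15\mu<17$, a contradiction.

Finally suppose that $c=9$, so that $e=3^4$ and $n=4$. If $r\geq2$, then
\eqref{partition} gives $\nu+r\leq14$. So $r=1$, there is a unique non-central
$3$-factor $V$, it has dimension $4$, and $G^M\cong G^V$. By Lemma~\ref{beta},
$14\leq\beta\leq\frac92|G^V|_3$, so $|G^V|_3=9$ by \eqref{threepart}. The chief
factors of $G^V$ that are $3$-groups are central, so $R$ is a Sylow $2$-subgroup
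of $G^V$. The group $G^V/R$ of order $9$ acts faithfully on $R/\Phi(R)$, which
has dimension at most $5$ over $\F_2$. So this module is the sum of two
non-isomorphic irreducible modules of dimension $2$ and at most one trivial
module. Hence $G^V$ has at most three conjugacy classes of maximal subgroups not
containing $R$, and at most four containing $R$. Thus $\nu+r\leq8$, a
contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that $G$ has a Kantor family of order $(s,t)$ and that $|G|$ is not a
prime power. By Proposition~\ref{twoprimes} and Burnside's theorem, we may label
the prime divisors of $|G|$ so that Hypothesis~\ref{hyp} holds. By
Proposition~\ref{six} and Lemma~\ref{ten}, we have $t\in\{18,48,54\}$, and so
$p\in\{2,3\}$. This contradicts Lemmas~\ref{ptwo} and~\ref{pthree}.
\end{proof}

\end{document}
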